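\documentclass[11pt,oneside]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prob}[thm]{Problem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title[Linear groups that do not virtually have UPP]
{Linear groups that do not virtually have the unique product property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that no finite index subgroup of $\SL_n(\Z)$ has the unique product property when $n\geq 21$, and that none is diffuse when $n\geq 3$. This answers questions of Bengi--Wise and Kionke--Raimbault, and disproves a conjecture of Craig--Linnell. We also construct a finitely generated torsion-free linear group in characteristic~$2$ all of whose finite index subgroups contain Promislow's group.
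\end{abstract}

\maketitle

\section{Introduction}

\begin{defn}[Unique products and ravels]
A group $G$ has the \emph{unique product property} (UPP) if, whenever $A,B\subset G$ are finite and nonempty, some element of $AB$ has exactly one expression $ab$ with $a\in A$ and $b\in B$.

A \emph{ravel} is a finite nonempty set $Z\subset G$ such that for each $z\in Z$ there is $g\neq 1$ with $gz\in Z$ and $g^{-1}z\in Z$. A group without ravels is \emph{diffuse}.
\end{defn}

Left-orderable groups are diffuse, and diffuse groups have UPP \cite{Bowditch}. All three properties pass to subgroups. The first torsion-free groups without UPP were found by Rips--Segev \cite{RipsSegev} and Promislow \cite{Promislow}. The latter example is the crystallographic group
$$P=\langle x,y \mid x^{-1}y^2x=y^{-2},\ y^{-1}x^2y=x^{-2}\rangle,$$
which later gave the counterexample to Kaplansky's unit conjecture \cite{Gardam}.

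Failure of UPP often disappears in a finite index subgroup. This happens for $P$, for residually finite hyperbolic groups \cite{Delzant,Bowditch}, and for lattices in $\mathrm{SO}(n,1)$, $\mathrm{SU}(n,1)$ and $\mathrm{Sp}(n,1)$ \cite{KR}. Kionke and Raimbault asked for a finitely generated, or finitely presented, torsion-free residually finite group that is not virtually diffuse. Ng found finitely generated examples among branch groups, and recorded the finitely presented case as open \cite{Ng}. Bengi and Wise then built a finitely generated torsion-free residually finite group that \emph{persistently contains} $P$, meaning that each of its finite index subgroups contains a copy of $P$ \cite{BW}. Their group is not linear, and they asked whether finitely generated linear groups virtually have UPP \cite[Problem~1.4]{BW}.

Our main result is that this fails already over $\Z$.

\begin{thm}\label{thm:main}
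Let $n\geq 21$. Then no finite index subgroup of $\SL_n(\Z)$ has the unique product property.
\end{thm}

For instance, the level~$3$ congruence subgroup of $\SL_{21}(\Z)$ is torsion-free, finitely presented and residually finite, and it does not virtually have UPP. So the finitely presented case of the question of Kionke and Raimbault is settled as well. The theorem also disproves the conjecture of Craig and Linnell \cite{CL} that uniform pro-$p$ groups have UPP, for every prime $p$. See Remark~\ref{rem:uniform}.

For diffuseness we obtain the whole range.

\begin{thm}\label{thm:diffuse}
$\SL_n(\Z)$ is virtually diffuse if and only if $n\leq 2$.
\end{thm}

This strengthens Witte Morris's theorem that finite index subgroups of $\SL_3(\Z)$ are not left-orderable \cite{Witte}. We borrow the key observation of his proof: each elementary matrix is a commutator of two others, and so it grows quadratically when they grow linearly.

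Theorem~\ref{thm:main} cannot be proved by finding copies of $P$. Nevertheless, the group of Bengi and Wise can be replaced by a linear one, in exactly one characteristic.

\begin{thm}\label{thm:two}
There is a $3$-generated torsion-free subgroup of $\GL_6(\F_2(t,w))$ that persistently contains $P$. Over a field of characteristic $\neq2$, no finitely generated linear group persistently contains $P$.
\end{thm}

One would like Theorem~\ref{thm:main} for all $n\geq 3$. We have not been able to prove or disprove this, and we do not claim that $21$ is optimal.

\begin{prob}
Does $\SL_n(\Z)$ virtually have UPP for some $n$ with $3\leq n\leq 20$?
\end{prob}

By Theorem~\ref{thm:diffuse}, a positive answer would give a group with UPP that is not diffuse, as sought in \cite[Question~1]{KR}.

\section{Triangular factorizations}\label{sec:LU}

Let $e_1,\dots,e_n$ be the standard column vectors, let $e_1^*,\dots,e_n^*$ be the standard row vectors, and let $E_{ij}(t)=I+te_ie_j^*$. Let $\Gamma(N)$ be the kernel of $\SL_n(\Z)\to\SL_n(\Z/N)$. We use the congruence subgroup property \cite{BLS,Mennicke}: for $n\geq3$, every finite index subgroup of $\SL_n(\Z)$ contains $\Gamma(N)$ for some $N\geq 1$.

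Let $L$ and $U$ be the groups of lower and upper unitriangular integer matrices. Each $z\in LU$ factors uniquely as $z=\ell u$ with $\ell\in L$ and $u\in U$. If $z\in\Gamma(N)$ then $\ell,u\in\Gamma(N)$, since modulo $N$ the matrix $\ell\equiv u^{-1}$ is both lower and upper unitriangular. We record the entries next to the diagonal:
$$\lambda(z)=(\ell_{21},\ell_{32},\dots,\ell_{n,n-1}),\qquad \mu(z)=(u_{12},u_{23},\dots,u_{n-1,n}).$$
The maps $\lambda:L\to\Z^{n-1}$ and $\mu:U\to\Z^{n-1}$ are homomorphisms. So for $\ell'\in L$, $z\in LU$ and $u'\in U$ we have
$$\lambda(\ell'zu')=\lambda(\ell')+\lambda(z),\qquad \mu(\ell'zu')=\mu(z)+\mu(u').$$
Say $z$ is \emph{neutral} if $z\in LU$ and $\lambda(z)=\mu(z)=0$.

\begin{defn}[Transvections]
In this text a \emph{transvection} is a matrix $I+vf$, where $v$ is an integer column vector, $f$ is an integer row vector, and their supports are disjoint. Two sets of indices are \emph{apart} if $|i-j|\geq2$ for all $i$ in the first and $j$ in the second. The transvection is \emph{wide} if the supports of $v$ and $f$ are apart.

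It is \emph{upper} if the support of $v$ lies entirely before that of $f$, and \emph{lower} if it lies entirely after. In either case, the support with the smaller indices is its \emph{low end}, and the other is its \emph{high end}.
\end{defn}

\begin{lem}\label{lem:commute}
Every wide transvection is neutral. Moreover, let $a=I+vf$ be an upper transvection and let $b=I+v'f'$ be a lower transvection.
\begin{enumerate}
\item If $f'v=0$ then $ab=b\,\big(I+(fv')\,vf'\big)\,a$.
\item If $fv'=0$ then $ab=b\,\big(I-(f'v)\,v'f\big)\,a$.
\item Suppose $a$ and $b$ are wide. If their low ends are apart, or their high ends are apart, then $ab$ is neutral.
\end{enumerate}
\end{lem}

\begin{proof}
Split $vf$ into its lower and upper parts $Y_-$ and $Y_+$. Disjointness of the supports gives $Y_-Y_+=0$, so $I+vf=(I+Y_-)(I+Y_+)$. In the wide case, neither factor has a nonzero entry next to the diagonal.

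Statements (1) and (2) follow by expanding both sides, using $fv=f'v'=0$.

For (3), apply (1) if the low ends are apart, and (2) if the high ends are apart. The middle factor is then a wide transvection. So all three factors are neutral, and $b\in L$ and $a\in U$.
\end{proof}

\section{Steering in unitriangular groups}\label{sec:steer}

Let $\omega_1,\dots,\omega_{n-1}$ be the standard basis of $\Z^{n-1}$, and let $D=\{\pm\omega_1,\dots,\pm\omega_{n-1}\}$ be the set of \emph{directions}. We give $\Z^{n-1}$ the $\ell^1$-norm $|\cdot|$. A vector $v$ is \emph{$\delta$-aligned} with $d\in D$ if $|v-pd|\leq\delta p$ for some $p\geq1$.

Imagine moving in $U$, where at each step we name a direction, and an opponent picks any move from a finite set that is aligned with it. The next lemma says that we can stay in a finite set forever, although we have no control over the other entries of the moves. The rescaling in its proof is the usual one from the asymptotic geometry of nilpotent groups \cite{Pansu}.

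\begin{lem}[Steering]\label{lem:steer}
For each $n\geq2$ there is $\delta=\delta(n)\in(0,1)$ with the following properties.
\begin{enumerate}
\item For each finite $S\subset U$, there are a finite nonempty set $\Omega\subset\langle S\rangle$ and a map $\theta:\Omega\to D$ such that $uh\in\Omega$ whenever $h\in\Omega$, $u\in S$, and $\mu(u)$ is $\delta$-aligned with $\theta(h)$.
\item For each finite $S'\subset L$, there are a finite nonempty set $\Omega'\subset\langle S'\rangle$ and a map $\theta':\Omega'\to D$ such that $h'\ell\in\Omega'$ whenever $h'\in\Omega'$, $\ell\in S'$, and $\lambda(\ell)$ is $\delta$-aligned with $\theta'(h')$.
\end{enumerate}
\end{lem}

\begin{proof}
Statement (2) is the transpose of (1), so we prove (1). Let $\|\cdot\|$ be the operator norm. For $d=\pm\omega_k$ write $E_d(t)=E_{k,k+1}(\pm t)$. Let $K$ be the compact set of real upper unitriangular matrices $g$ with $\|g-I\|\leq1$.

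There are constants $m$ and $C$, depending only on $n$, such that for each $g\in K$ we can write
\begin{equation}\label{eq:word}
g^{-1}=E_{d_m}(t_m)\cdots E_{d_1}(t_1)\qquad\text{with}\quad d_r\in D,\quad t_r\geq0,\quad \textstyle\sum_r t_r\leq C.
\end{equation}
Indeed, $g^{-1}$ is a product of matrices $E_{ij}(t)$, one for each $i<j$, with $t$ bounded. Now repeatedly use that $E_{ij}(t)$ is the commutator of $E_{i,i+1}(t)$ and $E_{i+1,j}(1)$ when $j>i+1$. We set
$$\delta=\frac{1}{2\,(2C+3)\,e^{3(C+1)}}.$$

Now let $S$ be given. For $R>0$, let $\phi$ be the automorphism of the real upper unitriangular group that divides the $(i,j)$ entry by $R^{j-i}$. Whenever $u\in S$ and $\mu(u)$ is $\delta$-aligned with $d$, fix a corresponding $p\geq 1$, and call $q=p/R$ the \emph{length} of $u$ in the direction $d$. We have $\|\phi(u)-E_d(q)\|\leq\delta q+O(R^{-2})$ and $q\geq 1/R$. As $S$ is finite, we can fix $R$ so large that for all such $u$ and $d$,
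\begin{equation}\label{eq:step}
q\leq\delta/m\qquad\text{and}\qquad\|\phi(u)-E_d(q)\|\leq2\delta q .
\end{equation}
In particular, $\phi(u)$ and $E_d(q)$ both have norm at most $e^{3q}$.

A \emph{start} is an element $h_0\in\langle S\rangle$ with $\phi(h_0)\in K$. The identity is a start. For each start, fix an expression \eqref{eq:word} for $\phi(h_0)^{-1}$. A \emph{run} begins at the position $h_0$ and has $m$ phases. At each step of phase $r$, the direction $d_r$ is announced, and the position is multiplied on the left by any $u\in S$ with $\mu(u)$ $\delta$-aligned with $d_r$. The phase ends as soon as the sum $\tau_r$ of the lengths of its steps exceeds $t_r$. At that point $t_r<\tau_r\leq t_r+\delta/m$.

The total length of a run is at most $C+1$. So every position $h$ of every run, finished or not, satisfies $\|\phi(h)\|\leq 2e^{3(C+1)}$. Only finitely many integer matrices satisfy this bound.

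We claim that a finished run ends at a start. Let $g$ be the product of its moves, so that it ends at $gh_0$. We use the telescoping inequality
$$\Big\|\prod_i P_i-\prod_i Q_i\Big\|\leq e^{\sum_i c_i}\sum_i\|P_i-Q_i\|,$$
which holds when $\|P_i\|,\|Q_i\|\leq e^{c_i}$ with $c_i\geq0$. Together with \eqref{eq:step}, it gives
\begin{align*}
\|\phi(g)-E_{d_m}(\tau_m)\cdots E_{d_1}(\tau_1)\|&\leq e^{3(C+1)}\cdot2\delta(C+1),\\
\|E_{d_m}(\tau_m)\cdots E_{d_1}(\tau_1)-\phi(h_0)^{-1}\|&\leq e^{C+1}\delta .
\end{align*}
Hence $\|\phi(g)-\phi(h_0)^{-1}\|\leq\frac12$. As $\|\phi(h_0)\|\leq2$, we get $\|\phi(gh_0)-I\|\leq1$, as claimed.

Let $\Omega$ be the set of current positions of unfinished runs, including the starts. For $h\in\Omega$, choose an unfinished run currently at $h$, and let $\theta(h)$ be the direction announced next. Any aligned $u\in S$ extends this run by one step. Either the run is still unfinished, or $uh$ is a start. In both cases $uh\in\Omega$.
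\end{proof}

From now on, \emph{aligned} means $\delta(n)$-aligned. It is important that $\delta$ does not depend on $S$ or $S'$.

\section{Ravels}\label{sec:ravel}

Kionke and Raimbault construct ravels in crystallographic groups from elements $g$ such that both $g$ and $g^{-1}$ move a given point inwards \cite[Section~3.2]{KR}. Commutators supply such elements in $\SL_3(\Z)$.

\begin{lem}\label{lem:inward}
Let $n=3$, let $T$ be a positive multiple of $2N$, and let $M=T^2/2$. For each $d\in D$ there are nontrivial elements $g_d,k_d\in\Gamma(N)$ such that, for both $\eps=\pm1$, we have $g_d^\eps,k_d^\eps\in LU$ and
$$|\lambda(g_d^\eps)-Md|\leq T,\qquad|\mu(g_d^\eps)|\leq T,\qquad
|\lambda(k_d^\eps)|\leq T,\qquad|\mu(k_d^\eps)-Md|\leq T.$$
\end{lem}

\begin{proof}
Let $\{i,j,m\}=\{1,2,3\}$ with $|i-j|=1$, and let $\eta=\pm1$. Let $g=\exp(Te_ie_m^*+\eta Te_me_j^*)$. Then
$$g^\eps=I+\eps T\,e_ie_m^*+\eps\eta T\,e_me_j^*+\eta M\,e_ie_j^*\ \in\ \Gamma(N).$$
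Multiplying out shows that
$$g^\eps=\begin{cases}
E_{3j}(\eps\eta T)\,E_{ij}(\eta M)\,E_{i3}(\eps T)&\text{if }m=3,\\
E_{i1}(\eps T)\,E_{ij}(-\eta M)\,E_{1j}(\eps\eta T)&\text{if }m=1.
\end{cases}$$
The first factor lies in $L$, the last lies in $U$, and the middle one does not depend on $\eps$. As $(i,j,\eta)$ varies, we obtain the elements $g_d$ when $i>j$, and the elements $k_d$ when $i<j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diffuse}]
For $n\leq2$ the group $\SL_n(\Z)$ is virtually free, and hence virtually diffuse. For $n\geq3$ it contains $\SL_3(\Z)$, so it suffices to find a ravel in each $\Gamma(N)\subset\SL_3(\Z)$.

Apply Lemma~\ref{lem:inward} with $T$ so large that $2T\leq\delta M$. Let $W$ be the set of $U$-factors of the elements $g_d^{\pm1}$, and let $W'$ be the set of $L$-factors of the elements $k_d^{\pm1}$. Define
\begin{align*}
S'&=\{w'\ell\ :\ w'\in W'\text{, and $\ell$ is the $L$-factor of some }g_d^{\pm1}\},\\
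S&=\{uw\ :\ w\in W\text{, and $u$ is the $U$-factor of some }k_d^{\pm1}\}.
\end{align*}
In each case $\lambda(w'\ell)$, respectively $\mu(uw)$, is within $2T$ of $Md$, and so is aligned with $d$. Let $\Omega',\Omega\subset\Gamma(N)$ be provided by Lemma~\ref{lem:steer}. We show that
$$Z\ =\ \Omega'W'\Omega\ \cup\ \Omega'W\Omega$$
is a ravel.

Suppose $z=h'w'h\in\Omega'W'\Omega$. Let $d=\theta'(h')$, write $g_d^\eps=\ell_\eps u_\eps$, and let $\gamma=(h'w')\,g_d\,(h'w')^{-1}$. For both signs,
$$\gamma^\eps z=(h'w'\ell_\eps)\,u_\eps\,h\ \in\ \Omega'W\Omega .$$

Suppose $z=h'wh\in\Omega'W\Omega$. Let $d=\theta(h)$, write $k_d^\eps=\ell_\eps u_\eps$, and let $\gamma=h'k_d\,h'^{-1}$. For both signs,
$$\gamma^\eps z=h'\,\ell_\eps\,(u_\eps wh)\ \in\ \Omega'W'\Omega .$$
In each case $\gamma$ is a nontrivial element of $\Gamma(N)$.
\end{proof}

\section{Sets without unique products}\label{sec:criterion}

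We use a doubling device in the spirit of the sets $\{1,a\}\{1,b\}$ of Rips and Segev \cite{RipsSegev}.

\begin{lem}\label{lem:double}
Let $X,Y$ be finite nonempty subsets of a group $G$, and let $s\in G$ be nontrivial. If $XsY\cup Xs^{-1}Y\subset XY$, then $G$ does not have UPP.
\end{lem}

\begin{proof}
The product of $X\cup Xs^{-1}$ and $Y\cup sY$ equals $XY$. Each of its elements has two distinct expressions $x\cdot y$ and $(xs^{-1})\cdot(sy)$.
\end{proof}

Steering reduces this hypothesis to a condition on $\lambda$ and $\mu$.

\begin{lem}\label{lem:criterion}
Let $A,B\subset\Gamma(N)$ be finite and nonempty, and let $s\in\Gamma(N)$ be nontrivial. Suppose each $z\in AsB\cup As^{-1}B$ lies in $LU$ and has the following property: for all $d',d\in D$ there is $z_*\in AB\cap LU$ such that
$$\lambda(z)-\lambda(z_*)\text{ is aligned with }d'\qquad\text{and}\qquad\mu(z)-\mu(z_*)\text{ is aligned with }d.$$
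Then $\Gamma(N)$ does not have UPP.
\end{lem}

\begin{proof}
Let $z=\ell u$ range over $AsB\cup As^{-1}B$, and let $z_*=\ell_*u_*$ range over $AB\cap LU$. Let $S'$ consist of all the elements $\ell\ell_*^{-1}$, and let $S$ consist of all the elements $u_*^{-1}u$. Lemma~\ref{lem:steer} provides $\Omega',\Omega\subset\Gamma(N)$. Set $X=\Omega'A$ and $Y=B\Omega$.

An element of $Xs^{\pm1}Y$ has the form $h'zh$ with $h'\in\Omega'$, $h\in\Omega$ and $z$ as above. Choose $z_*$ for the directions $d'=\theta'(h')$ and $d=\theta(h)$. Then
$$h'zh=(h'\ell\ell_*^{-1})\;z_*\;(u_*^{-1}uh)\ \in\ \Omega'AB\,\Omega=XY.$$
Now apply Lemma~\ref{lem:double}.
\end{proof}

\section{A family of transvections}\label{sec:family}

Fix $n=21$ and $N\geq1$. We will choose pairs of transvections whose commutator is a large matrix $E_{k,k+1}(M)$ or $E_{k+1,k}(M)$, and an element $s$ whose insertion between them destroys this commutator.

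Let
$$J=e_1e_2^*+e_2e_5^*+e_9e_{12}^*+e_{12}e_{13}^*+e_{17}e_{20}^*+e_{20}e_{21}^*.$$
Then $J^3=0$, and we define $s=\exp(2NJ)$. For $\eps=\pm1$ we have
$$s^\eps=I+2\eps NJ+2N^2J^2\ \in\ U\cap\Gamma(N),\qquad|\mu(s^\eps)|=6N.$$
Define a row vector and two column vectors by
$$\alpha=2N^2e_5^*-e_1^*,\qquad\beta_m=2N^2e_m-e_{m+4}\quad(m=9,17).$$
Their essential property is that the entry $2N^2$ is cancelled by both $s$ and $s^{-1}$:
\begin{equation}\label{eq:cancel}
\alpha s^{-\eps}=2\eps Ne_2^*-e_1^*,\qquad s^\eps\beta_m=-2\eps Ne_{m+3}-e_{m+4}.
\end{equation}

We cover the indices by three intervals, each labelled by the index that will be used to form its commutators:
$$I_9=[1,7],\qquad I_{17}=[7,15],\qquad I_5=[15,21].$$
Each pair $\{k,k+1\}$ lies in one of these intervals. If a row or column vector is supported in one of them, then it remains so after multiplication by $s^{\pm1}$.

Consider the following transvections in $\Gamma(N)$. Here $m\in\{9,17\}$, and the row vector $y$ and the column vector $x$ have entries in $N\Z$.
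\begin{align*}
\cA_m&=\{E_{im}(N): i\in I_m\}, & \cB_m&=\{I+\beta_my : y\text{ is supported in }I_m\},\\
\cA_5&=\{E_{5j}(N): j\in I_5\}, & \cB_5&=\{I+x\alpha : x\text{ is supported in }I_5\}.
\end{align*}
Let $\cA=\cA_9\cup\cA_{17}\cup\cA_5$ and $\cB=\cB_9\cup\cB_{17}\cup\cB_5$. The elements of $\cA$ are wide and upper.

Finally, let $\cV$ be the set of matrices $E_{l,l+1}(t)$ with $1\leq l<n$ and $t\in N\Z$. Note that $I\in\cV$. Multiplying a column vector on the left by an element of $\cV$ extends its support by at most one step downwards. Multiplying a row vector on the right extends its support by at most one step upwards.

\begin{lem}[Products with $s$]\label{lem:with}
Let $a\in\cA$, $u\in\cV$, $b\in\cB$ and $\eps=\pm1$. Then $z=aus^\eps b$ lies in $LU$, and
$$\lambda(z)=0,\qquad\mu(z)=\mu(u)+\mu(s^\eps).$$
\end{lem}

\begin{proof}
Let $g=us^\eps\in U$ and $b'=gbg^{-1}$. Then $z=ab'g$, so it suffices to show that $ab'$ is neutral. We have
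$$b'=I+(us^\eps\beta_m)(ys^{-\eps}u^{-1})\qquad\text{or}\qquad b'=I+(us^\eps x)(\alpha s^{-\eps}u^{-1}).$$
By \eqref{eq:cancel} and the remarks on supports, $b'$ is a wide lower transvection. The ends of $a$ and $b'$ are contained in the following sets.
$$
\begin{array}{c|cc}
a&\text{low end}&\text{high end}\\ \hline
\cA_9&[1,7]&\{9\}\\
\cA_{17}&[7,15]&\{17\}\\
\cA_5&\{5\}&[15,21]
\end{array}
\qquad\qquad
\begin{array}{c|cc}
b&\text{low end of }b'&\text{high end of }b'\\ \hline
\cB_9&[1,8]&[11,13]\\
\cB_{17}&[7,16]&[19,21]\\
\cB_5&[1,3]&[14,21]
\end{array}
$$
The low ends are apart in the three cases $(\cA_{17},\cB_5)$, $(\cA_5,\cB_{17})$ and $(\cA_5,\cB_5)$. The high ends are apart in the other six cases. Hence $ab'$ is neutral by Lemma~\ref{lem:commute}(3).
\end{proof}

\begin{lem}[Products without $s$]\label{lem:without}
Let $M\in2N^4\Z$, let $d\in D$, and let $u\in\cV$.
\begin{enumerate}
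\item There are $a\in\cA$ and $b\in\cB$ such that $aub\in LU$, with $\lambda(aub)=Md$ and $\mu(aub)=\mu(u)$.
\item There are $a\in\cA$ and $b\in\cB$ such that $ab\in LU$, with $\lambda(ab)=0$ and $\mu(ab)=Md$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $M$ may have either sign, we may assume $d=\omega_k$. In case (1) let $(i,j)=(k+1,k)$. In case (2) let $(i,j)=(k,k+1)$, and replace $u$ by $I$. In both cases $e_j^*u$ and $u^{-1}e_i$ are supported in $\{k,k+1\}$. Let $\tau=M/(2N^3)\in N\Z$.

We find $a\in\cA$ and $b\in\cB$ such that $b'=ubu^{-1}$ is a wide lower transvection and
\begin{equation}\label{eq:matched}
ab'=b'\,E_{ij}(M)\,a.
\end{equation}
This suffices, since then $aub=b'E_{ij}(M)\,au$, where $b'\in L$ and $a\in U$ are neutral.

Suppose $\{k,k+1\}\subset I_m$ with $m\in\{9,17\}$. Let
$$a=E_{im}(N),\qquad b=I+\tau\beta_m(e_j^*u),\qquad\text{so}\quad b'=I+\tau(u\beta_m)e_j^*.$$
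In case (1), we have $j\leq m-3$, and $u\beta_m$ is supported in $[m-1,m+4]$. In case (2), we have $j\leq m-2$, and $u\beta_m=\beta_m$ is supported in $[m,m+4]$. So $b'$ is wide and lower. The $m$-th entry of $u\beta_m$ is $2N^2$, because the $(m+1)$-st entry of $\beta_m$ is zero. Thus Lemma~\ref{lem:commute}(1) gives \eqref{eq:matched}.

Suppose $\{k,k+1\}\subset I_5$. Let
$$a=E_{5j}(N),\qquad b=I-\tau(u^{-1}e_i)\alpha,\qquad\text{so}\quad b'=I-\tau e_i(\alpha u^{-1}).$$
Here $i\geq15$, and $\alpha u^{-1}$ is supported in $[1,6]$. So $b'$ is wide and lower. The fifth entry of $\alpha u^{-1}$ is $2N^2$, because the fourth entry of $\alpha$ is zero. Thus Lemma~\ref{lem:commute}(2) gives \eqref{eq:matched}.
\end{proof}

Lemma~\ref{lem:criterion} requires steering in $L$ and $U$ at the same time. We arrange this by combining a large commutator on one side with a smaller elementary matrix on the other.

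\begin{proof}[Proof of Theorem~\ref{thm:main}]
As $\SL_{21}(\Z)$ embeds in $\SL_n(\Z)$ for $n\geq21$, it suffices to show that no $\Gamma(N)\subset\SL_{21}(\Z)$ has UPP. Choose positive integers $\rho\in N\Z$ and $M\in2N^4\Z$ with
$$6N\leq\delta\rho\qquad\text{and}\qquad\rho+6N\leq\delta M.$$
For $d=\pm\omega_k$, let $u_d=E_{k,k+1}(\pm\rho)$ and $\ell_d=E_{k+1,k}(\pm\rho)$. Thus $\mu(u_d)=\lambda(\ell_d)=\rho d$.

We build finite sets $A,B\subset\Gamma(N)$ by making two choices for each pair $(d',d)\in D\times D$.
\begin{enumerate}
\item[(I)] By Lemma~\ref{lem:without}(1), choose $a\in\cA$ and $b\in\cB$ such that $z_*=au_{-d}\,b$ has
$$\lambda(z_*)=-Md',\qquad\mu(z_*)=-\rho d.$$
Put $au_{-d}$ in $A$, and put $b$ in $B$.
\item[(II)] By Lemma~\ref{lem:without}(2), choose $a\in\cA$ and $b\in\cB$ such that $z_*=\ell_{-d'}\,ab$ has
$$\lambda(z_*)=-\rho d',\qquad\mu(z_*)=-Md.$$
Put $\ell_{-d'}\,a$ in $A$, and put $b$ in $B$.
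\end{enumerate}

We verify the hypothesis of Lemma~\ref{lem:criterion}. Let $z\in As^\eps B$ with $\eps=\pm1$, and let $d',d\in D$. By Lemma~\ref{lem:with}, we have $z\in LU$. There are two cases, according to the factor of $z$ that lies in $A$.

Suppose $z=au_c\,s^\eps b$ with $c\in D$. Then $\lambda(z)=0$ and $\mu(z)=\rho c+\mu(s^\eps)$ by Lemma~\ref{lem:with}. The element $z_*$ from (II) gives
$$\lambda(z)-\lambda(z_*)=\rho d',\qquad\mu(z)-\mu(z_*)=Md+\rho c+\mu(s^\eps).$$

Suppose $z=\ell_c\,as^\eps b$ with $c\in D$. Then $\lambda(z)=\rho c$ and $\mu(z)=\mu(s^\eps)$ by Lemma~\ref{lem:with}. The element $z_*$ from (I) gives
$$\lambda(z)-\lambda(z_*)=Md'+\rho c,\qquad\mu(z)-\mu(z_*)=\rho d+\mu(s^\eps).$$

In both cases, the choice of $\rho$ and $M$ ensures that the two differences are aligned with $d'$ and $d$ respectively.
\end{proof}

\section{Promislow's group in characteristic two}\label{sec:two}

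Recall that $P$ is torsion-free, and that $x^2,y^2,(xy)^2$ form a basis of a subgroup $\Z^3$ of index~$4$. Promislow realized $P$ inside a product of three infinite dihedral groups \cite{Promislow}. We enlarge each dihedral group so that it contains infinitely many involutions that can be combined.

Let $V$ be the additive group of $\F_2[t,t^{-1}]$. Let $\Lambda=V*V$, and write the elements of the two factors as $a(f)$ and $b(f)$ for $f\in V$. Let $\tau$ be the automorphism of $\Lambda$ that multiplies each factor by $t$.

\begin{lem}\label{lem:linear}
$\Lambda\rtimes\langle\tau\rangle$ embeds in $\GL_2(\F_2(t,w))$.
\end{lem}

\begin{proof}
A homomorphism is defined by
$$a(f)\mapsto\begin{pmatrix}1&wf(t)\\0&1\end{pmatrix},\qquad
b(f)\mapsto\begin{pmatrix}1&0\\wf(t^{-1})&1\end{pmatrix},\qquad
\tau\mapsto\begin{pmatrix}t&0\\0&1\end{pmatrix}.$$
Consider column vectors with entries $v_1,v_2\in\F_2(t)[w]$, and take degrees in $w$. For $f\neq0$, the matrix of $a(f)$ sends $\{\deg v_1<\deg v_2\}$ into $\{\deg v_1>\deg v_2\}$, and the matrix of $b(f)$ does the reverse. So $\Lambda$ embeds by the ping-pong lemma. The determinant detects the exponent of $\tau$.
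\end{proof}

Write $a_i=a(t^i)$ and $b_i=b(t^i)$, and define elements of $\Lambda^3$ by
$$x_i=(a_ib_i,\ a_i,\ a_i),\qquad y_i=(a_i,\ a_ib_i,\ b_i).$$
Let $G$ be the subgroup of $(\Lambda\rtimes\langle\tau\rangle)^3$ generated by $x_0$, $y_0$ and $(\tau,\tau,\tau)$. It contains $x_i$ and $y_i$ for all $i\in\Z$, and it embeds in $\GL_6(\F_2(t,w))$ by Lemma~\ref{lem:linear}.

\begin{lem}\label{lem:tf}
$G$ is torsion-free.
\end{lem}

\begin{proof}
Let $g\in G$ have finite order. Then its $\tau$-exponent is zero, so $g$ is a word in the $x_i$ and $y_i$. Consequently, under the abelianization $\Lambda\to V\times V$, the three coordinates of $g$ map to
$$(f+f',\,f),\qquad(f+f',\,f'),\qquad(f,\,f')$$
for some $f,f'\in V$. Each coordinate has finite order, and so is conjugate into a factor of $\Lambda$ \cite{LS}. Hence each of the three pairs has a zero entry, which forces $f=f'=0$. Since the factors inject into the abelianization, each coordinate of $g$ is trivial.
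\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
We show that $G$ persistently contains $P$. Let $G'\subset G$ have finite index. By the pigeonhole principle, there are $i\neq j$ such that $x_ix_j^{-1}$ and $y_iy_j^{-1}$ both lie in $G'$. The involutions $a=a_ia_j$ and $b=b_ib_j$ generate an infinite dihedral group. Conjugation by $(a_i,a_i,1)$ sends $x_ix_j^{-1}$ and $y_iy_j^{-1}$ to
$$x=(ba,\ a,\ a),\qquad y=(a,\ ba,\ b).$$
We compute
$$x^2=((ba)^2,1,1),\qquad y^2=(1,(ba)^2,1),\qquad(xy)^2=(1,1,(ab)^2).$$
So $x$ and $y$ satisfy the relations of $P$, and the resulting map $P\to\langle x,y\rangle$ is injective on the subgroup $\Z^3$. Its kernel is therefore finite, and hence trivial. Thus $G'$ contains a copy of $P$.

For the second statement we use Platonov's theorem (see \cite{Nica}). It says that a finitely generated linear group is virtually residually a finite $p$-group, where $p$ is the characteristic if this is positive, and $p$ is any sufficiently large prime otherwise. In characteristic $\neq2$ we may thus take $p$ odd. The abelianization of $P$ is $(\Z/4)^2$, so $P$ has no nontrivial finite $p$-quotient. Hence some finite index subgroup contains no copy of $P$.
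\end{proof}

\section{Concluding remarks}

\begin{rem}[uniform pro-$p$ groups]\label{rem:uniform}
Let $q=p$ for an odd prime $p$, and let $q=4$ for $p=2$. The kernel of $\GL_{21}(\Z_p)\to\GL_{21}(\Z/q)$ is a uniform pro-$p$ group \cite[Theorem~5.2]{DDMS}. It contains $\Gamma(q)$. By Theorem~\ref{thm:main}, neither it nor any of its open subgroups has UPP, contrary to the conjecture in \cite{CL}.
\end{rem}

\begin{rem}[units]
Kionke and Raimbault were motivated by the question of whether arithmetic groups virtually satisfy the unit conjecture. Theorem~\ref{thm:main} shows that this cannot be proved in general by way of unique products. However, our construction does not produce a nontrivial unit in the group ring of a congruence subgroup.
\end{rem}

\begin{rem}[persistent subgroups]
Bengi and Wise conjectured that each finitely generated residually finite group $H$ is persistently contained in another such group \cite[Conjecture~1.3]{BW}. This follows by combining two known facts. Ng's argument for infinite direct sums \cite[Section~4]{Ng} shows that $\bigoplus_{\mathbb N}H$ persistently contains $H$. And Wilson proved that every countable residually finite group, such as $\bigoplus_{\mathbb N}H$, embeds in a $2$-generated residually finite group \cite{Wilson}.
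\end{rem}

\end{document}
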